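\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\ip}[2]{\langle #1,#2 \rangle}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\AC}{\mathsf{AC}^0}

\begin{document}

\title{Learning Constant-Depth Circuits in Ising Models}
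\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Can constant-depth circuits be learned when the input variables are correlated?
For independent inputs, Linial, Mansour, and Nisan showed that such circuits are close to polynomials of polylogarithmic degree, and hence learnable in quasi-polynomial time.
We extend their theorem to every spectrally independent distribution that is either a bounded-degree Markov random field or an Ising model whose interaction matrix has bounded operator norm.
Our degree bound is within a constant factor of the optimal bound for the uniform distribution.
It covers the Ising and hard-core models on all bounded-degree graphs up to the tree uniqueness threshold, as well as the high-temperature Sherrington--Kirkpatrick model.
For bounded-degree Ising models we show that this threshold is sharp: beyond it, a depth-three circuit can be almost orthogonal to all polynomials of degree $n^{\Omega(1)}$.
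\end{abstract}

\section{Introduction}

Let $\mu$ be a distribution on $\{\pm1\}^n$, and let $f$ be a Boolean function computed by a circuit of size $s$ and depth $d$.
We ask how large $D$ must be so that
\begin{equation}\label{eq:problem}
\min_{\deg P\le D}\ \E_{X\sim\mu}\left[(f(X)-P(X))^2\right]\le\eps .
\end{equation}
Whenever \eqref{eq:problem} holds, polynomial regression learns $f$ from random examples in time $n^{O(D)}$, without any knowledge of $\mu$.

For the uniform distribution, Linial, Mansour, and Nisan \cite{LMN93} proved that polylogarithmic degree suffices for $\AC$, the class of circuits of polynomial size and constant depth.
Tal \cite{Tal17} found the optimal bound $D=O(\log s)^{d-1}\log(1/\eps)$.
Other product distributions were treated in \cite{FJS91,BOW10}.
These arguments rest on an orthogonal expansion that is unavailable once the coordinates are dependent, and extending them to natural correlated distributions is a long-standing problem.

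Kanade and Mossel \cite{KM15} proposed to study learning under Markov random fields, of which the Ising model is the basic example.
The strongest results on \eqref{eq:problem} that we know in this setting are recent.
Chandrasekaran, Gaitonde, Moitra, and Vasilyan \cite{CGMV26} learn $\AC$ in quasi-polynomial time under strong spatial mixing, on graphs of polynomial growth.
Feng, Yang, Yu, and Zhang \cite{FYYZ26} remove the growth condition for bounded-degree models that have a suitable local sampler.
Both works compose the circuit with a sampling algorithm and then apply Fourier analysis to the random bits of the sampler.

This leaves three questions.
Is a local sampler needed, or is spectral independence, the standard criterion for rapid mixing, enough?
Must correlations increase the degree by more than a constant factor?
And at what temperature does the theorem of \cite{LMN93} fail?
We answer all three.
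Below, $\beta_c=\operatorname{arctanh}(1/(\Delta-1))$ is the uniqueness threshold of the Ising model on the $\Delta$-regular tree.

\begin{theorem}[Informal version of Theorems~\ref{thm:main} and~\ref{thm:hard}]
Consider Ising models on graphs of maximum degree $\Delta\ge3$, with arbitrary fields and with couplings of absolute value at most $\beta$.
\begin{itemize}
\item If $\beta<\beta_c$, then \eqref{eq:problem} holds with $D=O(\log s)^{d-1}\log(1/\eps)$.
The same is true for every spectrally independent bounded-degree Markov random field, and for every spectrally independent Ising model of bounded operator norm.
\item If $\beta>\beta_c$, then for some such models a depth-three circuit of size $n$ requires $D=n^{\Omega(1)}$, for every fixed $\eps<1$.
\end{itemize}
\end{theorem}

The upper bound needs neither spatial mixing nor a lower bound on marginal probabilities.
It allows hard constraints, and it applies to dense spin glasses.
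Its proof also gives degree bounds for halfspaces and monotone functions.

Our plan resembles the work of Chen and Mossel \cite{CM23} on influence maximization.
They replace a global quantity by a local one, control the difference by the total influence of one pinned vertex at a time, and exploit that the local problem factors over clusters.
Our global quantity is the approximation error in \eqref{eq:problem}.
Revealing part of the configuration splits the rest into independent clusters, and the \emph{local} error is the error in this product space.
The main step, Proposition~\ref{prop:global-local}, bounds the global error by the local one.
Unlike \cite{CM23}, we use only the bound on total influence and not its decay with distance, which is why dense models are covered too.

The new ingredient is Lemma~\ref{lem:erasure}, which holds for every spectrally independent distribution.
It says that if a function is orthogonal to all polynomials of degree $D$, then averaging it over a random constant fraction of the coordinates shrinks it by $e^{-\Omega(D)}$.
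The case $D=0$ is a form of the local-to-global theorem \cite{KO20,AL20,ALO20}.
Higher-degree decompositions are known for high-dimensional expanders \cite{KO20,GLL22}, with error terms that call for much stronger expansion.
We instead show that a weighted logarithmic derivative is monotone.
This is a discrete analogue of the logarithmic convexity method for evolution equations \cite{AN67}; see \cite{KP23} for a version for log-concave measures.
The proofs are in Section~\ref{sec:alg}.

At low temperature, Sly's gadgets \cite{Sly10} let an Ising model imitate the wires of a circuit.
We apply them to a private circuit \cite{GMW87,ISW03} that samples hard inputs for the function of Minsky and Papert \cite{MP69}.
The link between approximate degree and secret sharing that underlies this is from \cite{BIVW16}.
The proof is in Section~\ref{sec:hard}.

\section{Preliminaries}

Let $V$ be a set of $n$ vertices, let $\Omega$ be a set of $q$ spins, and let $X$ be drawn from a distribution $\mu$ on $\Omega^V$.
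Norms and inner products of functions are those of $L^2(\mu)$.
A \emph{pinning} is a value $\tau$ of $X_S$ that has positive probability, where $S\subseteq V$, and $\mu^\tau$ is the corresponding conditional law.
We write $S\sim V_t$ when $S$ contains each vertex independently with probability $t$ and is independent of $X$.

\subsection{Ising models and Markov random fields}

The Ising model on a graph $G=(V,E)$, with couplings $\beta\in\R^E$ and fields $h\in\R^V$, is
\[
\mu(x)\propto\exp\Big(\sum_{uv\in E}\beta_{uv}x_ux_v+\sum_{v\in V}h_vx_v\Big),\qquad x\in\{\pm1\}^V .
\]
Its \emph{interaction matrix} $J$ is the symmetric matrix with entries $\beta_{uv}$ on the edges and $0$ elsewhere.
As in \cite{CM23}, $\MM(\Delta,\gamma)$ denotes the Ising models of maximum degree at most $\Delta$ in which $(\Delta-1)\tanh|\beta_{uv}|\le\gamma$ on every edge.

We call $\mu$ a \emph{Markov random field} on $G$ if, for every $A\subseteq V$, the configurations on the connected components of $G[A]$ are independent given $X_{V\setminus A}$.
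This includes every distribution proportional to a product of nonnegative vertex and edge weights.

\subsection{Total influence and spectral independence}

\begin{definition}[Spectral Independence \cite{ALO20}]
Let $\eta\ge0$.
The distribution $\mu$ is \emph{$\eta$-spectrally independent} if, for every pinning $\tau$ of a set $S$ and all functions $a_v:\Omega\to\R$,
\begin{equation}\label{eq:SI}
\Var_{\mu^\tau}\Big(\sum_{v\notin S}a_v(X_v)\Big)\le(1+\eta)\sum_{v\notin S}\Var_{\mu^\tau}\big(a_v(X_v)\big).
\end{equation}
\end{definition}

For two spins, let $\Psi(u,v)=\mu^\tau(X_v=+\mid X_u=+)-\mu^\tau(X_v=+\mid X_u=-)$ for distinct vertices whose spins are not determined by $\tau$, and let $\Psi(u,u)=0$.
The correlation matrix of these spins is similar to $I+\Psi$.
Thus \eqref{eq:SI} holds whenever the \emph{total influence} $\sum_v|\Psi(u,v)|$ of every vertex is at most $\eta$.

\begin{lemma}[Known examples]\label{lem:examples}
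Fix $\Delta\ge3$ and $\delta\in(0,1)$.
The following distributions are $\eta$-spectrally independent with $\eta$ independent of $n$.
\begin{itemize}
\item Ising models in $\MM(\Delta,1-\delta)$ \cite{CLV20}; see \cite[Lemma 2.1]{CM23}.
\item Hard-core models of maximum degree $\Delta$ and fugacity at most $(1-\delta)\frac{(\Delta-1)^{\Delta-1}}{(\Delta-2)^\Delta}$ \cite{ALO20,CLV20}.
\item Uniform proper $q$-colorings of graphs of maximum degree $\Delta$, for $q>11\Delta/6$ \cite{BCC22,Liu21}.
\item Ising models on arbitrary graphs with $\lambda_{\max}(J)-\lambda_{\min}(J)\le1-\delta$ \cite{EKZ22}.
\end{itemize}
\end{lemma}

The last item follows by applying the Poincar\'e inequality of \cite{EKZ22} to linear functions.
With high probability it includes the Sherrington--Kirkpatrick model, whose couplings are independent $N(0,\beta^2/n)$ variables, for every fixed $\beta<1/4$.

\subsection{Low-degree approximation and learning}

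Let $\PP_D$ be the linear span of the functions that depend on at most $D$ coordinates.
For $\Omega=\{\pm1\}$, these are the polynomials of degree at most $D$.

\begin{definition}[Global Error]
The \emph{global} error of $f:\Omega^V\to\R$ at degree $D$ is
\[
\Err_D(f)=\min_{P\in\PP_D}\norm{f-P}^2 .
\]
\end{definition}

Boolean functions take values in $\{\pm1\}$.
A circuit of size $s$ has $s$ AND and OR gates of unbounded fan-in, and its inputs are the indicators $\one[x_v=c]$ and their negations.
A halfspace is a function $\operatorname{sign}(a_0+\sum_va_v(x_v))$.

In \emph{agnostic learning} of a class $\mathcal F$, we receive independent pairs $(X,Y)$ with $X\sim\mu$ and $Y\in\{\pm1\}$.
With probability at least $9/10$, we must output a hypothesis whose error is at most $\min_{f\in\mathcal F}\Pr(f(X)\ne Y)+\eps$.

\begin{lemma}[\cite{KKMS08}]\label{lem:regression}
There is an absolute constant $c>0$ such that, if $\Err_D(f)\le c\eps^2$ for all $f\in\mathcal F$, then $L^1$ polynomial regression learns $\mathcal F$ agnostically in time $(qn)^{O(D)}\poly(1/\eps)$.
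\end{lemma}

We need three facts about a Boolean function $F$ on the uniform cube $\{\pm1\}^N$.
Let $\widehat F$ denote its Fourier transform.
Let $\NS_p(F)$ be the probability that $F$ changes when each bit is flipped independently with probability $p\le1/2$.

\begin{lemma}[\cite{Tal17,Per04,OD14}]\label{lem:uniform}
There is an absolute constant $C_0\ge2$ for which the following hold.
\begin{itemize}
\item If $F$ has a circuit of size $s\ge2$ and depth $d\ge2$, then $\sum_{|T|\ge k}\widehat F(T)^2\le2e^{-k/L}$ for all $k\ge0$, where $L=(C_0\log s)^{d-1}$.
\item If $F$ is a function of $m$ halfspaces, then $\NS_p(F)\le C_0m\sqrt p$.
\item If $F$ is increasing or decreasing in each variable, then $\NS_p(F)\le p\sqrt N$.
\end{itemize}
\end{lemma}

\subsection{Main results}

\begin{theorem}[Algorithmic Result]\label{thm:main}
Suppose that $\mu$ is $\eta$-spectrally independent and is either
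\begin{enumerate}[(i)]
\item a Markov random field on a graph of maximum degree at most $\Delta$, or
\item an Ising model with $\norm{J}_{\mathrm{op}}\le b$ and arbitrary fields.
\end{enumerate}
There is a constant $K$, depending only on $\eta$ and on $\Delta$ or $b$, such that for all $\eps\in(0,1/2)$ we have $\Err_D(f)\le\eps$ in each of the following cases:
\begin{enumerate}[(a)]
\item $f$ has a circuit of size $s\ge2$ and depth $d\ge2$, and $D\ge K(C_0\log s)^{d-1}\log(1/\eps)$;
\item $f$ is a Boolean function of $m$ halfspaces, and $D\ge Km^2/\eps^2$;
\item $\mu$ is as in (ii), $f$ is a monotone Boolean function, and $D\ge K\sqrt n/\eps$.
\end{enumerate}
In particular, circuits are agnostically learnable under $\mu$ in time $(qn)^{O(\log s)^{d-1}\log(1/\eps)}$, and functions of $m$ halfspaces in time $(qn)^{O(m^2/\eps^4)}$.
\end{theorem}

The theorem applies to every distribution in Lemma~\ref{lem:examples}.

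\begin{theorem}[Hardness Result]\label{thm:hard}
For all $\Delta\ge3$ and $\delta>0$ there is $c>0$ with the following property.
For infinitely many $n$, there are an $n$-vertex Ising model in $\MM(\Delta,1+\delta)$ and a circuit $f$ of depth three and size at most $n$ such that $\Err_{n^c}(f)\ge1-o(1)$.
\end{theorem}

Theorem~\ref{thm:hard} is unconditional.
It concerns polynomial approximation, and we do not claim hardness for all learning algorithms.
Neither theorem treats the critical family $\MM(\Delta,1)$.

\section{Algorithmic Result}\label{sec:alg}

We localize the problem by giving the approximating polynomial some side information.
This information should be rich enough to make the model a product over clusters.
It should also be obtainable without reading a constant fraction of the spins.

\begin{definition}[Decoupling]\label{def:decoupling}
Let $\alpha\in(0,1)$.
An \emph{$\alpha$-decoupling} of $\mu$ is a random variable $Z$, jointly distributed with $X$, that determines a family of disjoint subsets of $V$, called \emph{clusters}, with two properties.
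\begin{enumerate}[(1)]
\item Given $Z$, the spins outside the clusters are determined, and the configurations on the clusters are independent.
\item Select each cluster by an independent fair coin. Let $Z'$ consist of $Z$, the selected clusters, and the spins on them.
Then $(X,Z')$ can be coupled with a set $S\sim V_{1-\alpha}$ so that $Z'$ and $X$ are independent given $(S,X_S)$.
\end{enumerate}
\end{definition}

Given $Z$, every function $f$ has an Efron--Stein decomposition over the clusters \cite[Section 8.3]{OD14}.
Let $W_j(f)$ be the squared norm of its part of level $j$, averaged over $Z$.
Then $\sum_jW_j(f)=\norm f^2$.

\begin{definition}[Local Error]
The \emph{local} error of $f$ at degree $k$ is $\Err^Z_k(f)=\sum_{j>k}W_j(f)$.
\end{definition}

This is the error of the best approximation by a sum of functions of at most $k$ clusters, where the functions may depend on $Z$ in an arbitrary way.
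Our first proposition says that, under spectral independence, this freedom saves only a constant factor in the degree.

\begin{proposition}\label{prop:global-local}
Let $\mu$ be $\eta$-spectrally independent, let $Z$ be an $\alpha$-decoupling of $\mu$, and put $K_0=(6+6\eta)\alpha^{-2-2\eta}$.
For every $f:\Omega^V\to\R$ and every integer $k\ge1$,
\[
\sqrt{\Err_{K_0k}(f)}\le\sqrt{\Err^Z_k(f)}+e^{-k}\norm f .
\]
\end{proposition}

The second proposition solves the local problem.

\begin{proposition}\label{prop:local}
Every distribution as in (i) or (ii) of Theorem~\ref{thm:main} has an $\alpha$-decoupling $Z$, where $\alpha$ depends only on $\Delta$ or $b$, such that for all integers $k\ge2$,
\[
\Err^Z_k(f)\le3e^{-k/(8L)},\qquad
\Err^Z_k(f)\le\frac{4C_0m}{\sqrt k},\qquad
\Err^Z_k(f)\le\frac{4\sqrt n}{k}
\]
for $f$ as in (a), (b), and (c), respectively. Here $L=(C_0\log s)^{d-1}$.
\end{proposition}

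\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $Z$ from Proposition~\ref{prop:local}.
Since $\norm f=1$, Proposition~\ref{prop:global-local} gives
\[
\Err_{K_0k}(f)\le2\,\Err_k^Z(f)+2e^{-2k}.
\]
In the three cases, let $k$ be a sufficiently large absolute constant times $L\log(1/\eps)$, $m^2/\eps^2$, or $\sqrt n/\eps$, rounded up.
Then both terms on the right are at most $\eps/2$.
The statements about learning follow from Lemma~\ref{lem:regression}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:global-local}}

Fix a nonzero $g\in L^2(\mu)$.
For $S\subseteq V$ and $t\in[0,1]$, define
\[
R(S)=\E[g(X)\mid X_S]\in L^2(\mu),\qquad
\Phi(t)=\E_{S\sim V_t}\norm{R(S)}^2=\sum_{S\subseteq V}t^{|S|}(1-t)^{n-|S|}\norm{R(S)}^2 .
\]
When $g$ has mean zero, $\Phi(t)$ is the mean squared influence of a random pinning on $g$.
It is a polynomial in $t$, it is positive on $(0,1]$, and $\Phi(1)=\norm g^2$.

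For a function $F$ of $S$, write $\partial_vF(S)=F(S\cup\{v\})-F(S\setminus\{v\})$.
In the next two lemmas $t\in(0,1)$, expectations are over $S\sim V_t$, and sums over $u\ne v$ run over ordered pairs.
The first lemma uses spectral independence to bound the interaction between two pinned vertices.

\begin{lemma}\label{lem:derivatives}
If $\mu$ is $\eta$-spectrally independent, then
\[
\Phi'(t)=\sum_v\E\norm{\partial_vR}^2
\qquad\text{and}\qquad
\Phi''(t)\ge\sum_{u\ne v}\E\norm{\partial_u\partial_vR}^2-\frac{2\eta}{1-t}\,\Phi'(t).
\]
\end{lemma}

\begin{proof}
Let $\varphi(S)=\norm{R(S)}^2$.
Differentiating the product measure gives $\Phi'=\sum_v\E\,\partial_v\varphi$ and $\Phi''=\sum_{u\ne v}\E\,\partial_u\partial_v\varphi$.
Conditional expectations are orthogonal projections, so
\begin{equation}\label{eq:pythagoras}
\varphi(S')-\varphi(S)=\norm{R(S')-R(S)}^2\qquad\text{whenever }S\subseteq S'.
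\end{equation}
This proves the formula for $\Phi'$.

Suppose now that $u,v\notin S$.
Put $a_u=R(S\cup\{u\})-R(S)$, define $a_v$ likewise, and put $a_{uv}=R(S\cup\{u,v\})-R(S)$.
The projection of $a_{uv}$ onto the functions of $X_{S\cup\{u\}}$ is $a_u$.
Hence $\ip{a_{uv}}{a_u}=\norm{a_u}^2$, and similarly for $v$.
By \eqref{eq:pythagoras},
\[
\partial_u\partial_v\varphi(S)=\norm{a_{uv}}^2-\norm{a_u}^2-\norm{a_v}^2
=\norm{a_{uv}-a_u-a_v}^2-2\ip{a_u}{a_v}.
\]
Note that $a_{uv}-a_u-a_v=\partial_u\partial_vR(S)$.
Neither $\partial_u\partial_v\varphi$ nor $\partial_u\partial_vR$ depends on whether $u$ and $v$ belong to $S$, so we may condition on $u,v\notin S$.
This gives
\begin{equation}\label{eq:second}
\Phi''=\sum_{u\ne v}\E\norm{\partial_u\partial_vR}^2-\frac{2}{(1-t)^2}\,\E\sum_{\substack{u,v\notin S\\u\ne v}}\ip{a_u}{a_v}.
\end{equation}
Under each pinning of $S$, the function $a_v$ has mean zero and depends only on $X_v$.
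Averaging \eqref{eq:SI} over the pinning shows that the inner sum in \eqref{eq:second} is at most $\eta\sum_{v\notin S}\norm{a_v}^2$.
The expectation of this bound is $\eta(1-t)\Phi'$.
\end{proof}

The second lemma holds for every $\mu$.
Although the spins are dependent, the coordinates of $S$ are independent, so we can use Fourier analysis in $S$.

\begin{lemma}\label{lem:fourier}
We have
\[
\sum_{u\ne v}\E\norm{\partial_u\partial_vR}^2\ge\frac{\Phi'(t)^2}{\Phi(t)}-\frac{\Phi'(t)}{t(1-t)}.
\]
\end{lemma}

\begin{proof}
Let $\sigma^2=t(1-t)$.
The functions $\chi_T(S)=\prod_{v\in T}\big((\one[v\in S]-t)/\sigma\big)$ form an orthonormal basis under $V_t$.
Expand $R(S)=\sum_T\chi_T(S)R_T$ with $R_T\in L^2(\mu)$, and let $w_T=\norm{R_T}^2$.
We have $\partial_v\chi_T=\sigma^{-1}\chi_{T\setminus\{v\}}$ for $v\in T$, and $\partial_v\chi_T=0$ otherwise.
Parseval's identity and the formula for $\Phi'$ give
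\[
\Phi=\sum_Tw_T,\qquad
\sigma^2\Phi'=\sum_T|T|\,w_T,\qquad
\sigma^4\sum_{u\ne v}\E\norm{\partial_u\partial_vR}^2=\sum_T(|T|^2-|T|)\,w_T .
\]
By Cauchy--Schwarz, $\sum_T|T|^2w_T\ge(\sigma^2\Phi')^2/\Phi$. The claim follows.
\end{proof}

Together these lemmas carry the order of vanishing of $\Phi$ at $t=0$ to the whole interval.

\begin{lemma}\label{lem:erasure}
Let $\mu$ be $\eta$-spectrally independent, and let $g$ be orthogonal to $\PP_D$ for an integer $D\ge0$.
For every $\alpha\in(0,1)$,
\[
\E_{S\sim V_{1-\alpha}}\big\lVert\E[g\mid X_S]\big\rVert^2\le\exp\left(-\frac{(D+1)\,\alpha^{2+2\eta}}{2+2\eta}\right)\norm g^2 .
\]
\end{lemma}

\begin{proof}
We may assume that $g\ne0$.
Let $y=\Phi'/\Phi$.
By Lemmas~\ref{lem:derivatives} and~\ref{lem:fourier},
\[
y'=\frac{\Phi''}{\Phi}-y^2\ge-\left(\frac1t+\frac{1+2\eta}{1-t}\right)y .
\]
Equivalently, the function $t\,y(t)\,(1-t)^{-1-2\eta}$ is nondecreasing on $(0,1)$.
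Its limit at $t=0$ is the order of vanishing of the polynomial $\Phi$ at $0$.
This order is at least $D+1$, because $R(S)=0$ whenever $|S|\le D$.
Therefore
\[
(\log\Phi)'(t)=y(t)\ge(D+1)(1-t)^{1+2\eta}.
\]
Integrating from $1-\alpha$ to $1$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:global-local}]
Let $D=\lfloor K_0k\rfloor$, and let $g$ be $f$ minus its orthogonal projection onto $\PP_D$.
Then $g$ is orthogonal to $\PP_D$ and $\Err_{K_0k}(f)=\norm g^2=\ip gf$.

Let $Z'$ and $S$ be as in Definition~\ref{def:decoupling}.
Conditioning on $Z'$ retains an Efron--Stein component exactly when all of its clusters are selected.
Hence
\[
\sum_j2^{-j}W_j(g)=\E\big[\E[g\mid Z']^2\big]
\overset{\text{(1)}}{\le}\E\big[\E[g\mid S,X_S]^2\big]
\overset{\text{(2)}}{\le}e^{-3k}\norm g^2 .
\]
Here (1) is Jensen's inequality, since $\E[g\mid Z']=\E[\,\E[g\mid S,X_S]\mid Z']$ by conditional independence.
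Step (2) is Lemma~\ref{lem:erasure} with $D+1\ge K_0k$.
It follows that $\sum_{j\le k}W_j(g)\le2^ke^{-3k}\norm g^2\le e^{-2k}\norm g^2$.

Split $\ip gf$ into the levels up to $k$ and those above $k$.
Cauchy--Schwarz on each part gives
\[
\norm g^2=\ip gf\le e^{-k}\norm g\,\norm f+\norm g\sqrt{\Err_k^Z(f)},
\]
which is the desired bound.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:local}}

We construct the two decouplings, and then compare the local error with the uniform cube.

\begin{lemma}\label{lem:mrf}
A Markov random field on a graph of maximum degree at most $\Delta\ge1$ has an $\alpha$-decoupling with $\alpha=2^{-\Delta^2-\Delta-2}$.
\end{lemma}

\begin{proof}
Let $A\sim V_{1/2}$ and $Z=(A,X_{V\setminus A})$, and let the clusters be the components of $G[A]$.
Property (1) is the Markov property.

Let $B$ be the union of the unselected clusters.
The pair $(A,B)$ is independent of $X$, and $Z'$ is a function of $(A,B,X_{V\setminus B})$.
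For property (2) it therefore suffices to couple $B$ with $S\sim V_{1-\alpha}$, independently of $X$, so that $V\setminus S\subseteq B$.

Write $\kappa(a)$ for the number of components of $G[a]$.
Each pair $(a,b)$ in which $b$ is a union of components of $G[a]$ has probability $2^{-n-\kappa(a)}$.
Fix $b$ and $v\notin b$, and map such a pair to
\[
a'=(a\cup\{v\})\setminus(N(v)\setminus b),\qquad b'=b\cup\{v\},
\]
where $N(v)$ is the set of neighbors of $v$.
No edge joins $b'$ to $a'\setminus b'$, so $b'$ is a union of components of $G[a']$.
Adding a vertex raises $\kappa$ by at most $1$, and deleting one raises it by at most $\Delta-1$.
Thus $\kappa(a')\le\kappa(a)+\Delta^2$.
The map is at most $2^{\Delta+1}$-to-one, and so
\[
\Pr(B=b)\le2^{\Delta^2+\Delta+1}\,\Pr(B=b\cup\{v\}).
\]
Hence $v\in B$ has conditional probability at least $\alpha$, whatever is known about the other vertices.
Revealing $B$ one vertex at a time gives the required coupling.
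\end{proof}

For Ising models we use the Hubbard--Stratonovich transformation, as in \cite{BB19}.

\begin{lemma}\label{lem:ising}
An Ising model with $\norm J_{\mathrm{op}}\le b$, where $b>0$, has an $\alpha$-decoupling with $\alpha=\Pr(N(0,1)>\sqrt{2b})$ whose clusters are the single vertices.
\end{lemma}

\begin{proof}
Let $M=(J+bI)^{1/2}$ and $Z=MX+\xi$, where $\xi$ is an independent standard Gaussian vector.
Since $|x|^2=n$, the conditional probability of $X=x$ given $Z$ is proportional to
\[
\exp\left(\tfrac12x^\top Jx+h^\top x-\tfrac12|Z-Mx|^2\right)\propto\exp\left((h+MZ)^\top x\right).
\]
This is a product measure, which proves property (1).

The matrix $M_0=M/\sqrt{2b}$ has operator norm at most $1$.
We may therefore generate $Z$ as
\[
Y=\sqrt{2b}\,X+\xi',\qquad Z=M_0Y+(I-M_0^2)^{1/2}\xi'',
\]
with independent standard Gaussian vectors $\xi'$ and $\xi''$.
The minimum of the two densities of $N(\pm\sqrt{2b},1)$ has integral $2\alpha$.
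So $Y_v$ can be generated as follows.
With probability $2\alpha$, draw it from the normalized minimum without reading $X_v$.
Otherwise, read $X_v$ and draw it from the normalized remainder of its density.

Let $S$ be the set of vertices that are read in this procedure or selected for $Z'$.
Then $S\sim V_{1-\alpha}$, and $Z'$ is generated using only the spins in $S$.
This proves property (2).
\end{proof}

The next lemma uses the two-sample reduction of Blais, O'Donnell, and Wimmer \cite{BOW10}.
Given $Z$, draw $X^+$ and $X^-$ independently from the conditional law of $X$.
For a vector $z$ of signs indexed by the clusters, let $X^z$ agree with $X^{z_C}$ on each cluster $C$, and with both samples elsewhere.
Define the random function $F(z)=f(X^z)$.

\begin{lemma}\label{lem:two-sample}
For every $\theta\in\R$,
\[
\sum_jW_j(f)\,\theta^j=\E\sum_T\widehat F(T)^2\,(2\theta-1)^{|T|}.
\]
\end{lemma}

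\begin{proof}
Both sides are polynomials in $\theta$, so we may assume that $\theta\in[1/2,1]$.
Let $z$ be uniform, and obtain $z'$ by flipping each sign independently with probability $1-\theta$.
The right side is $\E[F(z)F(z')]$.
Given $Z$, the configuration $X^z$ has the law of $X$, and $X^{z'}$ arises from it by resampling each cluster independently with probability $1-\theta$.
Hence $\E[f(X^z)f(X^{z'})]$ also equals the left side.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Use the decoupling of Lemma~\ref{lem:mrf} in case (i) and that of Lemma~\ref{lem:ising} in case (ii).
As a function of $z$, each indicator $\one[X^z_v=c]$ is a constant or a literal.

In case (a), $F$ therefore has a circuit of size $s$ and depth $d$.
Put $\theta=1+1/(4L)$.
By Lemma~\ref{lem:uniform},
\[
\sum_T\widehat F(T)^2(2\theta-1)^{|T|}\le\sum_T\widehat F(T)^2e^{|T|/(2L)}
\le1+\int_0^\infty\frac{e^{u/(2L)}}{2L}\cdot2e^{-u/L}\,du=3 .
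\]
Lemma~\ref{lem:two-sample} now gives $\Err_k^Z(f)\le3\theta^{-k}\le3e^{-k/(8L)}$.

For the other cases, put $\theta=1-1/k$.
Since $\theta^j\le1/e$ for $j>k$, Lemma~\ref{lem:two-sample} gives
\[
\tfrac12\,\Err_k^Z(f)\le\sum_jW_j(f)(1-\theta^j)=2\,\E\,\NS_{1/k}(F).
\]
In case (b), $F$ is a function of $m$ halfspaces.
In case (c), the clusters are single vertices, so $F$ is increasing or decreasing in each of its $n$ variables.
Both bounds follow from Lemma~\ref{lem:uniform}.
\end{proof}

\section{Hardness Result}\label{sec:hard}

Spectral independence can fail beyond the threshold because a large graph can store one bit in its phase.
We use the following form of Sly's gadget.
It is the statement in \cite{CGG16} that non-uniqueness supports nearly independent phase-correlated spins, restricted to the terminals on one side of the gadget.

\begin{theorem}[\cite{Sly10,GSV16,CGG16}]\label{thm:gadget}
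Let $\Delta\ge3$, and let $\beta<0$ be rational with $(\Delta-1)\tanh|\beta|>1$.
There are $-1<m_0<m_1<1$ such that the following holds for every integer $t\ge1$ and every $\eps\in(0,1)$.
There is a graph of maximum degree at most $\Delta$ with $\poly(t/\eps)$ vertices, a set $T$ of $t$ terminals of degree at most $\Delta-1$, and a phase function $Y$ from configurations to $\{0,1\}$.
Under the Ising model $\gamma$ on this graph with coupling $\beta$ and no field, for all $w\in\{0,1\}$ and $\tau\in\{\pm1\}^T$,
\[
\pi_w:=\gamma(Y=w)\ge\frac1{\poly(t/\eps)},\qquad
\left|\frac{\gamma(X_T=\tau\mid Y=w)}{\prod_{u\in T}\frac12(1+m_w\tau_u)}-1\right|\le\eps .
\]
\end{theorem}

We will use one gadget for each node of a circuit that samples hard inputs.
A polynomial can read all the gadgets, so even the internal nodes of this circuit must not reveal the label.

\begin{lemma}\label{lem:private}
For every integer $r\ge2$ there is a circuit of binary NAND gates with $N$ nodes, where $r\le N\le\poly(r)$ and each node takes part in $O(1)$ gates, for which the following holds.
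Let $W\in\{0,1\}^N$ list the values of all nodes on a uniformly random input.
There is a label $\ell=\ell(W)\in\{\pm1\}$ such that:
\begin{enumerate}[(1)]
\item $\ell$ agrees with an AND of at most $r$ ORs of coordinates of $W$, except with probability at most $re^{-r}$;
\item $\E[\ell\,\psi(W)]=0$ for every function $\psi$ of fewer than $r/5$ coordinates.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: hard inputs.}
We follow the symmetrization argument of \cite{MP69}.
Let $M$ be the least power of two with $M\ge4r^2$.
From a seed of uniform bits, form the sum $Q$ of $2r$ bits.
From other bits of the seed, form independent uniform integers $U_{ij}\in\{0,\dots,M-1\}$ for odd $i\in[1,2r]$ and $1\le j\le Mr$.
Put
\[
y_{ij}=\one[U_{ij}<(Q-i)^2],\qquad \ell=(-1)^Q .
\]
If $Q$ is odd, row $Q$ of $y$ is zero.
If $Q$ is even, each row is zero with probability at most $(1-1/M)^{Mr}\le e^{-r}$.
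Thus $\bigwedge_i\bigvee_jy_{ij}$ computes $\ell$ with error at most $re^{-r}$.

If $\psi$ depends on fewer than $r$ entries of $y$, then $\E[\psi(y)\mid Q]$ is a polynomial in $Q$ of degree less than $2r$.
Such a polynomial is orthogonal to the parity of $2r$ bits, so
\begin{equation}\label{eq:MP}
\E[\ell\,\psi(y)]=0 .
\end{equation}

\emph{Step 2: hiding the computation.}
Fix a NAND circuit of size $\poly(r)$ that computes $y$ from the seed, in which each entry of $y$ has its own output gate that feeds no other gate.
We apply the construction of \cite{GMW87,ISW03}.
Every value $a$ in this circuit is represented by shares $a_1,\dots,a_r$ with $a=a_1\oplus\dots\oplus a_r$.
The shares of the seed bits are uniform input bits of the new circuit.
For a gate $c=1\oplus ab$, take a fresh input bit $e_{ij}$ for each $i<j$, and compute
\[
e_{ji}=e_{ij}\oplus a_ib_j\oplus a_jb_i\quad(i<j),\qquad
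e_{ii}=a_ib_i\oplus\one[i=1],\qquad
c_i=\bigoplus_je_{ij}.
\]
Then $\bigoplus_ic_i=c$.
Finally, recover each entry of $y$ by adding its shares.
All long sums are computed through their partial sums, so every gate has fan-in at most five.

Say that index $i$ \emph{owns} all $i$-th shares, all nodes $e_{ij}$, and the partial sums leading to each $c_i$.
Fix a proper subset $I$ of $\{1,\dots,r\}$, and call the values owned by $I$ the \emph{view}.
We claim that the view is independent of the seed.
This is clear for the shares of the seed bits.
Now consider the gates in order.
For $i\in I$ and $j\notin I$, the bit $e_{ij}$ is masked by the fresh bit of the pair $\{i,j\}$, which enters no other $e$-node of this gate owned by $I$.
For $i,j\in I$, the bit $e_{ij}$ is computed from the earlier view and, if $i\neq j$, the fresh bit of that pair.
So, given all earlier nodes, the law of the new part of the view depends only on the earlier view.
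This proves the claim.

At an output gate, the fresh bits of the pairs outside $I$ affect neither the view nor any other gate of the original circuit.
They shift $(c_j)_{j\notin I}$ by a uniform vector of even weight.
Hence, given the seed and the view, these shares are uniform subject to their sum, independently for different outputs.

Every node is owned by one index or is a function of the shares of one output.
So any set of fewer than $r$ nodes is determined by the view of a proper subset $I$ and the shares of fewer than $r$ outputs.
Its law given the seed depends only on those entries of $y$.
By \eqref{eq:MP}, every function of these nodes is orthogonal to $\ell$.

\emph{Step 3: bounded degree.}
Replace each gate by a NAND circuit of constant size, and distribute each value through a binary tree of double negations.
Every new node is a function of at most five old nodes, which gives (2).
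\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Take the circuit of Lemma~\ref{lem:private}, and let $r\to\infty$.
For bits $x,y,z$, the quadratic expression
\[
xy+(1-z)(3-2x-2y)
\]
vanishes when $z=1-xy$, and is at least $1$ otherwise.
Let $H(w)$ be the sum of these expressions over all gates.
It has bounded coefficients on its nonconstant terms, and each variable interacts with $O(1)$ others.
Define $\nu(w)\propto e^{-NH(w)}$ on $\{0,1\}^N$.
The vector $W$ is uniform on the zeros of $H$, and all other assignments have total weight at most $2^Ne^{-N}$.
Therefore
\begin{equation}\label{eq:nu}
\nu(w)\ge(1-o(1))\,\Pr(W=w)\qquad\text{uniformly in }w .
\end{equation}

We next realize $\nu$ by phases.
Choose a rational $\beta<0$ with $1<(\Delta-1)\tanh|\beta|\le1+\delta$.
For each variable $w_i$, take a copy of the gadget of Theorem~\ref{thm:gadget} with $\eps=N^{-2}$ and $t=CN^2$, where $C$ is a large constant.
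For each interacting pair $ij$, join $N^2$ pairs of terminals of the two gadgets by edges of coupling $b_{ij}$.
In gadget $i$, give $N^2$ further terminals a field $a_i$.
Each terminal is used at most once, so the maximum degree is at most $\Delta$, and at least $N^2$ terminals of each gadget remain unused.

Let $I(\tau)$ be the Boltzmann weight of the added edges and fields.
Let $Q_w$ be the product law on all terminals in which those of gadget $i$ have mean $m_{w_i}$.
Then
\[
\E_{Q_w}I=\prod_{ij}\big(\cosh b_{ij}+m_{w_i}m_{w_j}\sinh b_{ij}\big)^{N^2}\prod_i\big(\cosh a_i+m_{w_i}\sinh a_i\big)^{N^2}.
\]
The logarithm of this expression is a quadratic polynomial in $w$.
Its coefficient of $w_iw_j$ is $N^2\big((m_1-m_0)^2b_{ij}+O(b_{ij}^2)\big)$.
By continuity, some $b_{ij}=O(1/N)$ makes it equal to the corresponding coefficient of $-NH$.
These edges contribute $O(N)$ to the coefficient of $w_i$, while the field contributes $N^2\big((m_1-m_0)a_i+O(a_i^2)\big)$.
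Since $|\log(\pi_1/\pi_0)|=O(\log N)$, we can then choose $a_i=O(1/N)$ so that
\begin{equation}\label{eq:match}
\Big(\prod_i\pi_{w_i}\Big)\E_{Q_w}I\ \propto\ \nu(w).
\end{equation}
For large $r$, the resulting Ising model $\mu$ lies in $\MM(\Delta,1+\delta)$ and has $\poly(r)$ vertices.

For $w\in\{0,1\}^N$, define a distribution $\mu_w$ as follows.
Draw the terminals from the law proportional to $Q_w(\tau)I(\tau)$.
Then fill in each gadget $i$ independently from $\gamma$, conditioned on its terminals and on having phase $w_i$.
By Theorem~\ref{thm:gadget} and \eqref{eq:match}, the ratio of $\mu$ to $\sum_w\nu(w)\mu_w$ is $1+O(N\eps)$ at every configuration.
Together with \eqref{eq:nu}, this gives the pointwise bound
\begin{equation}\label{eq:dominate}
\mu\ge(1-o(1))\,\mu^*,\qquad\text{where }\mu^*=\E[\mu_W].
\end{equation}

Under $\mu_w$, the joined pairs of terminals and the remaining single terminals are mutually independent.
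The joint law of any $D$ gadgets thus depends only on the coordinates of $w$ at these gadgets and their neighbors, of which there are $O(D)$.
By Lemma~\ref{lem:private}(2), there is a constant $c'>0$ such that $\ell$, viewed as a function of the phases, is orthogonal to $\PP_{c'r}$ in $L^2(\mu^*)$.

On the other hand, the unused terminals of gadget $i$ are independent under $\mu_w$, with mean $m_{w_i}$.
By Hoeffding's inequality, a threshold function of $O(\log N)$ of them equals $w_i$ with probability at least $1-N^{-2}$.
This function has a DNF of size $\poly(N)$.
Substitute these DNFs into the AND of ORs from Lemma~\ref{lem:private}(1), and merge the two adjacent layers of OR gates.
We obtain a depth-three circuit $f$ of size $\poly(r)$ with $\mu^*(f\ne\ell)=o(1)$.
For every $P\in\PP_{c'r}$,
\[
\norm{f-P}_{L^2(\mu^*)}\ge\norm{\ell-P}_{L^2(\mu^*)}-\norm{f-\ell}_{L^2(\mu^*)}\ge1-o(1).
\]
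By \eqref{eq:dominate}, $\Err_{c'r}(f)\ge1-o(1)$ under $\mu$.
Finally, add isolated vertices until their total number $n=\poly(r)$ exceeds the size of $f$.
This does not change the error, since the new spins can be averaged out of any polynomial.
As $c'r\ge n^c$ for some constant $c>0$, the theorem follows.
\end{proof}

\begin{thebibliography}{CGMV26}
\small

\bibitem[AL20]{AL20} V.~L. Alev and L.~C. Lau. Improved analysis of higher order random walks and applications. In \emph{STOC}, 2020.

\bibitem[ALO20]{ALO20} N.~Anari, K.~Liu, and S.~Oveis Gharan. Spectral independence in high-dimensional expanders and applications to the hardcore model. In \emph{FOCS}, 2020.

\bibitem[AN67]{AN67} S.~Agmon and L.~Nirenberg. Lower bounds and uniqueness theorems for solutions of differential equations in a Hilbert space. \emph{Comm. Pure Appl. Math.}, 20, 1967.

\bibitem[BB19]{BB19} R.~Bauerschmidt and T.~Bodineau. A very simple proof of the LSI for high temperature spin systems. \emph{J. Funct. Anal.}, 276, 2019.

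\bibitem[BCC+22]{BCC22} A.~Blanca, P.~Caputo, Z.~Chen, D.~Parisi, D.~\v{S}tefankovi\v{c}, and E.~Vigoda. On mixing of Markov chains: coupling, spectral independence, and entropy factorization. In \emph{SODA}, 2022.

\bibitem[BIVW16]{BIVW16} A.~Bogdanov, Y.~Ishai, E.~Viola, and C.~Williamson. Bounded indistinguishability and the complexity of recovering secrets. In \emph{CRYPTO}, 2016.

\bibitem[BOW10]{BOW10} E.~Blais, R.~O'Donnell, and K.~Wimmer. Polynomial regression under arbitrary product distributions. \emph{Machine Learning}, 80, 2010.

\bibitem[CGG+16]{CGG16} J.-Y. Cai, A.~Galanis, L.~A. Goldberg, H.~Guo, M.~Jerrum, D.~\v{S}tefankovi\v{c}, and E.~Vigoda. \#BIS-hardness for 2-spin systems on bipartite bounded degree graphs in the tree non-uniqueness region. \emph{J. Comput. System Sci.}, 82, 2016.

\bibitem[CGMV26]{CGMV26} G.~Chandrasekaran, J.~Gaitonde, A.~Moitra, and A.~Vasilyan. Learning $\AC$ under graphical models. Preprint, 2026.

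\bibitem[CLV20]{CLV20} Z.~Chen, K.~Liu, and E.~Vigoda. Rapid mixing of Glauber dynamics up to uniqueness via contraction. In \emph{FOCS}, 2020.

\bibitem[CM23]{CM23} Z.~Chen and E.~Mossel. Influence maximization in Ising models. arXiv:2309.05206, 2023.

\bibitem[EKZ22]{EKZ22} R.~Eldan, F.~Koehler, and O.~Zeitouni. A spectral condition for spectral gap: fast mixing in high-temperature Ising models. \emph{Probab. Theory Related Fields}, 182, 2022.

\bibitem[FJS91]{FJS91} M.~Furst, J.~Jackson, and S.~Smith. Improved learning of $\AC$ functions. In \emph{COLT}, 1991.

\bibitem[FYYZ26]{FYYZ26} W.~Feng, X.~Yang, Y.~Yu, and Y.~Zhang. Learning $\AC$ under locally sampleable graphical models. Preprint, 2026.

\bibitem[GLL22]{GLL22} T.~Gur, N.~Lifshitz, and S.~Liu. Hypercontractivity on high dimensional expanders. In \emph{STOC}, 2022.

\bibitem[GMW87]{GMW87} O.~Goldreich, S.~Micali, and A.~Wigderson. How to play any mental game. In \emph{STOC}, 1987.

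\bibitem[GSV16]{GSV16} A.~Galanis, D.~\v{S}tefankovi\v{c}, and E.~Vigoda. Inapproximability of the partition function for the antiferromagnetic Ising and hard-core models. \emph{Combin. Probab. Comput.}, 25, 2016.

\bibitem[ISW03]{ISW03} Y.~Ishai, A.~Sahai, and D.~Wagner. Private circuits: securing hardware against probing attacks. In \emph{CRYPTO}, 2003.

\bibitem[KKMS08]{KKMS08} A.~T. Kalai, A.~Klivans, Y.~Mansour, and R.~Servedio. Agnostically learning halfspaces. \emph{SIAM J. Comput.}, 37, 2008.

\bibitem[KM15]{KM15} V.~Kanade and E.~Mossel. MCMC learning. In \emph{COLT}, 2015.

\bibitem[KO20]{KO20} T.~Kaufman and I.~Oppenheim. High order random walks: beyond spectral gap. \emph{Combinatorica}, 40, 2020.

\bibitem[KP23]{KP23} B.~Klartag and E.~Putterman. Spectral monotonicity under Gaussian convolution. \emph{Ann. Fac. Sci. Toulouse Math.}, 32, 2023.

\bibitem[Liu21]{Liu21} K.~Liu. From coupling to spectral independence and blackbox comparison with the down-up walk. In \emph{RANDOM}, 2021.

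\bibitem[LMN93]{LMN93} N.~Linial, Y.~Mansour, and N.~Nisan. Constant depth circuits, Fourier transform, and learnability. \emph{J. ACM}, 40, 1993.

\bibitem[MP69]{MP69} M.~Minsky and S.~Papert. \emph{Perceptrons}. MIT Press, 1969.

\bibitem[O'D14]{OD14} R.~O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.

\bibitem[Per04]{Per04} Y.~Peres. Noise stability of weighted majority. arXiv:math/0412377, 2004.

\bibitem[Sly10]{Sly10} A.~Sly. Computational transition at the uniqueness threshold. In \emph{FOCS}, 2010.

\bibitem[Tal17]{Tal17} A.~Tal. Tight bounds on the Fourier spectrum of $\AC$. In \emph{CCC}, 2017.

\end{thebibliography}

\end{document}
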